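\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\nf}{\operatorname{nf}}
\newcommand{\hd}{\operatorname{head}}
\newcommand{\Ball}{\operatorname{Ball}}

\begin{document}

\title[Garside shadows and rewriting systems]{Garside shadows and finite complete rewriting systems for Coxeter and Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In 1994, Hermiller constructed finite complete rewriting systems for several classes of Coxeter groups, leaving the general case open. We show that every finitely generated Coxeter group has one, with left-hand sides of length two. Its irreducible words come from the voracious projection of a finite Garside shadow. We then extend this projection to graphs whose geodesics merge in bounded time, where joins need not exist. This gives finite complete rewriting systems for all Artin groups of FC type and all chamber-transitive lattices in buildings. It also shows that a group acting geometrically on a building or on a weakly modular graph has such a system after taking a free product with a free group.
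\end{abstract}

\section{Introduction}

A finite complete rewriting system for a group is a finite presentation whose relations, applied from left to right in any order, bring every word to a unique normal form (see \S\ref{sub:rewriting}). Such a system solves the word problem and yields a classifying space with finitely many cells in each dimension \cite{Brown}. Its normal forms are described by finitely many forbidden subwords, which is much more restrictive than being a regular language.

For Coxeter groups, the search for these systems goes back to le Chenadec \cite{LC}, whose complete systems are infinite in general. Hermiller \cite{He} found finite ones in rank at most three, and for groups avoiding certain special subgroups of rank three. The right-angled case also follows from work of Hermiller and Meier on graph products \cite{HM-graph}. To our knowledge the general case has remained open; see \cite[\S7.2]{DDM} for a summary. The automatic structure of Brink and Howlett \cite{BH} does not settle it, since its normal forms may need infinitely many forbidden subwords. Among Artin groups, finite complete systems are known in the right-angled case \cite{HM-graph}, and for spherical type and defining graphs based on trees \cite{HM-Artin}. Recently Gray and Linton \cite{GL} obtained them for graphs of free groups, in a stable sense which allows an extra free factor.

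Our starting point is the \emph{voracious projection}, which Osajda and Przytycki \cite{OP} used to prove that Coxeter groups are biautomatic. Following a proposal of Hohlweg and Parkinson, Dos Santos \cite{DS} defined it for every Garside shadow, and observed that the resulting factorisations can be recognised on pairs of consecutive factors. We take these factors as generators, and replace every bad pair by its own factorisation. For Artin \emph{monoids}, where letters never cancel, the analogous construction is due to Dehornoy and Guiraud \cite{DG}, building on \cite{DDH}.

\begin{theorem}\label{thm:coxeter}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $B$ be a finite Garside shadow in it. Then $W$ has a finite complete rewriting system on the alphabet $B\setminus\{\id\}$ whose left-hand sides have two letters. In particular, every finitely generated Coxeter group has a finite complete rewriting system.
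\end{theorem}

The proof is short, but it uses joins in the weak order. Most of the paper is devoted to doing without them. We isolate a metric property of graphs, called \emph{merging} (Definition \ref{def:merging}), which finite Garside shadows imply and which suffices to build a voracious projection. Write $F_r$ for the free group of rank $r$.

\begin{theorem}\label{thm:graph}
Let $G$ act on a connected, locally finite, merging graph, with finite vertex stabilisers and $n<\infty$ orbits of vertices. Then $G*F_{n-1}$ has a finite complete rewriting system. In particular, if the action is vertex-transitive, then so does $G$.
\end{theorem}

Chamber graphs of buildings are merging. So are weakly modular graphs, which include the median, systolic and Helly graphs \cite{CCHO}. Below, buildings have finite rank and finite panels, and graphs are locally finite. An action is \emph{geometric} if it has finite stabilisers and finitely many orbits, on chambers or on vertices respectively.

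\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Every Artin group of FC type has a finite complete rewriting system.
\item So does every group acting geometrically and chamber-transitively on a building, or geometrically and vertex-transitively on a weakly modular graph.
\item If $G$ acts geometrically on a building or on a weakly modular graph, then $G*F_r$ has a finite complete rewriting system for some $r\geq0$, and $G$ is of type $F_\infty$.
\end{enumerate}
\end{cor}

Part (3) applies to uniform lattices in semisimple groups over non-archimedean local fields, and to Artin groups of large type, which are systolic \cite{HO-large}. Our argument does not remove the free factor in (3).

\medskip

\noindent\textbf{Organization.} Section \ref{sec:prelim} fixes notation for rewriting systems and the weak order. Section \ref{sec:garside} treats Garside shadows and proves Theorem \ref{thm:coxeter}. In Section \ref{sec:merging} we introduce merging graphs and give the two families of examples. In Section \ref{sec:nf} we construct a normal form from a merging graph and show that it is recognised locally. Section \ref{sec:termination} proves termination, and with it Theorem \ref{thm:graph} and Corollary \ref{cor:main}.

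\section{Preliminaries}\label{sec:prelim}

\subsection{Rewriting systems}\label{sub:rewriting}

Let $A$ be a set and $A^*$ the free monoid on it. A \emph{rewriting system} is a set $\R$ of pairs of words, called \emph{rules} and written $u\to v$. Applying this rule replaces a word $xuy$ by $xvy$. A word to which no rule applies is \emph{irreducible}. The system is \emph{terminating} if there is no infinite sequence of applications of rules. It is \emph{complete} if, in addition, every word can be rewritten to only one irreducible word. It is a system \emph{for} a group $G$ if the monoid presented by $A$ and $\R$ is isomorphic to $G$, and it is \emph{finite} if $A$ and $\R$ are finite.

\begin{lemma}\label{lem:criterion}
Let $\phi:A^*\to G$ be a surjective homomorphism, and let $\R$ be a terminating system with $\phi(u)=\phi(v)$ for every rule $u\to v$. If $\phi$ is injective on irreducible words, then $\R$ is a complete rewriting system for $G$.
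\end{lemma}

\begin{proof}
Every word can be rewritten to an irreducible word, and the result is determined by the image under $\phi$. So $\R$ is complete, and two words are equivalent under $\R$ exactly when they have the same image.
\end{proof}

\subsection{The right weak order}

Let $(W,S)$ be a Coxeter system with $S$ finite and with length function $\ell$. Write $u\preceq w$ if $\ell(u)+\ell(u^{-1}w)=\ell(w)$. In this case $u^{-1}w$ is a \emph{suffix} of $w$. For $s\in S$ we have $s\preceq w$ if and only if $\ell(sw)<\ell(w)$. We use two standard facts \cite[\S\S3.1--3.2]{BB}.
\begin{enumerate}
\item[(W1)] Every subset of $W$ with an upper bound has a least one, its \emph{join}, denoted by $\vee$.
\item[(W2)] If $u\preceq w$, then $g\mapsto ug$ is an order isomorphism from the interval $[\id,u^{-1}w]$ onto $[u,w]$.
\end{enumerate}

\section{Garside shadows}\label{sec:garside}

\subsection{The projection}

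\begin{defin}[\cite{DH,HNW}]
A \emph{Garside shadow} is a set $B$ with $S\subseteq B\subseteq W$ that contains all suffixes of its elements and the join of each of its bounded subsets. For $w\in W$, let $\pi_B(w)$ be the join of $\{b\in B:b\preceq w\}$.
\end{defin}

Thus $\pi_B(w)$ is the largest element of $B$ below $w$, and it is trivial only for $w=\id$. Dyer and Hohlweg \cite{DH} proved that every Coxeter system of finite rank has a finite Garside shadow. Fix one, $B$, for the rest of this section.

The next two lemmas belong to the basic theory of Garside shadows; compare \cite{DH,HNW} and \cite[\S5]{DS}. We include proofs, since both are essential here.

\begin{lemma}\label{lem:complement}
If $u\in W$ and $b\in B$ have an upper bound, then $u^{-1}(u\vee b)\in B$.
\end{lemma}

\begin{proof}
We induct on $\ell(u)$, the case $u=\id$ being trivial. Let $w=u\vee b$ and choose $s\in S$ with $s\preceq u$. Then $c=s\vee b$ exists and lies in $B$, and so does its suffix $sc$. Since $w=u\vee c$, fact (W2) gives $sw=su\vee sc$. Hence $u^{-1}w=(su)^{-1}(su\vee sc)$, which lies in $B$ by induction.
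\end{proof}

\begin{lemma}\label{lem:pair}
Let $a\in B$, $g\in W$ and $h=\pi_B(g)$. If $\pi_B(ah)=a$, then $\pi_B(ag)=a$.
\end{lemma}

\begin{proof}
The hypothesis gives $a\preceq ah$, that is, $\ell(ah)=\ell(a)+\ell(h)$. We first show that $a\preceq ag$. Suppose not, and multiply $g$ on the left by the letters of a reduced word for $a$, one at a time. At the first drop in length we find a suffix $su$ of $a$, with $s\in S$ and $\ell(su)=\ell(u)+1$, such that $u\preceq ug$ and $s\preceq ug$. The element $t=u^{-1}(u\vee s)$ lies in $B$ by Lemma \ref{lem:complement}, and $t\preceq g$ by (W2). Therefore $t\preceq h$, and $s\preceq ut\preceq uh$. But $\ell(suh)=1+\ell(u)+\ell(h)$, because $su$ is a suffix of $a$. This is a contradiction.

Now let $c=\pi_B(ag)$, so that $a\preceq c\preceq ag$. The suffix $a^{-1}c$ of $c$ lies in $B$ and is below $g$, hence below $h$. By (W2) we have $c\preceq ah$. Thus $c\preceq\pi_B(ah)=a$.
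\end{proof}

\subsection{The rewriting system}

Let $A=B\setminus\{\id\}$. To distinguish words from products, we write words over $A$ as tuples. Define the word $\nf(w)$ recursively: $\nf(\id)$ is empty, and for $w\neq\id$ the word $\nf(w)$ is the letter $\pi_B(w)$ followed by $\nf(\pi_B(w)^{-1}w)$. The lengths of its letters add up to $\ell(w)$. It records the iteration of the voracious projection $g\mapsto g\pi_B(g^{-1})$ of \cite{DS}, starting at $g=w^{-1}$.

\begin{defin}
The system $\R_B$ has one rule
\[
(a,b)\longrightarrow\nf(ab)
\]
for each pair $a,b\in A$ with $\pi_B(ab)\neq a$.
\end{defin}

\begin{proof}[Proof of Theorem \ref{thm:coxeter}]
The system $\R_B$ is finite, its rules hold in $W$, and $A\supseteq S$ generates $W$ as a monoid. We check the other hypotheses of Lemma \ref{lem:criterion}.

Define the \emph{weight} of $(b_1,\ldots,b_m)$ to be $\sum\ell(b_i)$. A rule with $\ell(ab)<\ell(a)+\ell(b)$ lowers the weight. Any other rule preserves it and satisfies $a\preceq ab$. In that case $a$ is strictly below $\pi_B(ab)$, so applying the rule increases the sequence $(\ell(b_1),\ell(b_2),\ldots)$ in the lexicographic order. There are finitely many words of each weight, so $\R_B$ is terminating.

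Let $(b_1,\ldots,b_m)$ be irreducible. Then $\pi_B(b_m)=b_m$, and $\pi_B(b_ib_{i+1})=b_i$ for $i<m$. Lemma \ref{lem:pair} and descending induction give $\pi_B(b_i\cdots b_m)=b_i$ for all $i$. Hence the word equals $\nf(b_1\cdots b_m)$, and is determined by the element it represents.
\end{proof}

\section{Merging graphs}\label{sec:merging}

\subsection{Definition and examples}

Let $X$ be a connected graph, with path metric $d$ on its vertices. Write $\Ball(p,r)$ for the closed ball of radius $r$ about $p$, and
\[
I(a,y)=\{z:d(a,z)+d(z,y)=d(a,y)\}.
\]
We will often use that $I(z,y)\subseteq I(a,y)$ whenever $z\in I(a,y)$.

\begin{defin}\label{def:merging}
Let $\beta\geq1$ be an integer. The graph $X$ is \emph{$\beta$-merging} if for every vertex $y$, all adjacent vertices $a,a'$ and every $z\in I(a',y)$, there is a vertex
\[
z'\in I(z,y)\cap I(a,y)\qquad\text{with}\qquad d(z,z')\leq\beta.
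\]
It is \emph{merging} if it is $\beta$-merging for some $\beta$.
\end{defin}

In words, a geodesic from $a'$ to $y$ can be diverted at any moment so that it meets a geodesic from $a$ to $y$ within $\beta$ steps, while remaining geodesic. Dropping the requirement $z'\in I(z,y)$ gives Lang's condition of stable intervals \cite{Lang}.

The \emph{chamber graph} of a building has the chambers as vertices, two of them being adjacent if they share a panel. Let $\delta$ be the Weyl distance. We need two standard properties \cite[Chapters 4 and 5]{AB}. First, every panel contains a unique chamber nearest to a given chamber $y$, and its other chambers are one step farther from $y$. Second, $I(p,y)$ lies in an apartment, so $z\mapsto\delta(p,z)$ is an isometry from $I(p,y)$ onto the weak order interval $[\id,\delta(p,y)]$ with the word metric.

\begin{prop}\label{prop:building}
Let $B$ be a finite Garside shadow in $(W,S)$, where $S\neq\emptyset$. The chamber graph of any building of type $(W,S)$ is $\beta$-merging for $\beta=\max\{\ell(b):b\in B\}$.
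\end{prop}

\begin{proof}
Let $y,a,a',z$ be as in Definition \ref{def:merging}, and let $a_0$ be the chamber nearest to $y$ in the panel containing $a$ and $a'$. Then $a_0\in I(a,y)\cap I(a',y)$. If $a_0=a'$, take $z'=z$.

Otherwise $s=\delta(a',a_0)$ lies in $S$. Both $s$ and $u=\delta(a',z)$ are below $\delta(a',y)$, so there is a chamber $z'\in I(a',y)$ with $\delta(a',z')=u\vee s$. It lies in $I(z,y)$ and in $I(a_0,y)\subseteq I(a,y)$. By Lemma \ref{lem:complement}, $d(z,z')=\ell(u^{-1}(u\vee s))\leq\beta$.
\end{proof}

Given a vertex $y$, call $b$ a \emph{successor} of $a$ if $b$ is adjacent to $a$ and $d(b,y)=d(a,y)-1$. A connected graph is \emph{weakly modular} \cite{CCHO} if the following hold for every $y$.
\begin{enumerate}
\item[(T)] Two adjacent vertices at the same distance from $y$ have a common successor.
\item[(Q)] Two distinct non-adjacent successors of a vertex have a common successor.
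\end{enumerate}

\begin{prop}\label{prop:wm}
Weakly modular graphs are $1$-merging.
\end{prop}

\begin{proof}
Fix $y$. We claim that if $a$ is a successor of $a'$ and $z\in I(a',y)$, then $z$ or a successor of $z$ lies in $I(a,y)$. We induct on $d(a',z)$. If $z=a'$, the successor $a$ works. Otherwise choose a successor $z_1$ of $a'$ with $z\in I(z_1,y)$. If $z_1=a$, we are done. If not, then $a$ and $z_1$ have a common successor $a_1$, by (T) or (Q). The inductive hypothesis for $a_1$, $z_1$ and $z$ puts $z$ or one of its successors in $I(a_1,y)\subseteq I(a,y)$. This proves the claim.

Two other positions of adjacent vertices $a,a'$ remain. If $a'$ is a successor of $a$, take $z'=z$. If $d(a,y)=d(a',y)$, let $a_0$ be a common successor and apply the claim to $a_0$ and $a'$, noting that $I(a_0,y)\subseteq I(a,y)$.
\end{proof}

\subsection{Gates}

From now on, $G$ and $X$ are as in Theorem \ref{thm:graph}, and $X$ is $\beta$-merging. Balls of a given radius have bounded cardinality, so we may set
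\[
M=\beta\cdot\max_p|\Ball(p,\beta)|.
\]

\begin{defin}
A vertex $z$ is an \emph{$r$-gate} for the pair $(p,y)$ if $z\in I(a,y)$ for every $a\in\Ball(p,r)$.
\end{defin}

For example, $p$ is a $0$-gate, and $y$ is an $r$-gate for every $r$. If $p\neq y$, then $p$ is not a $\beta$-gate, since it has a successor.

\begin{lemma}\label{lem:gate}
Every pair $(p,y)$ has a $\beta$-gate $z$ with $d(p,z)\leq M$.
\end{lemma}

\begin{proof}
List $\Ball(p,\beta)$ as $a_0=p,a_1,\ldots,a_m$, so that each $a_i$ with $i\geq1$ is adjacent to an earlier vertex. Let $z_0=p$, and suppose that $z_{i-1}$ lies in $I(a_j,y)$ for all $j<i$. Apply Definition \ref{def:merging} to $a_i$ and an earlier neighbour. We obtain $z_i\in I(z_{i-1},y)\cap I(a_i,y)$ with $d(z_{i-1},z_i)\leq\beta$, and $z_i$ lies in $I(a_j,y)$ for all $j\leq i$. Take $z=z_m$.
\end{proof}

The next lemma replaces the monotonicity of the voracious projection, \cite[Lem 5.1]{OP} and \cite[Lem 4.4]{DS}. It holds for every choice of gates, which is why we will not need a least one.

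\begin{lemma}\label{lem:iterate}
If $z$ is an $r$-gate for $(p,y)$ and $z'$ is a $\beta$-gate for $(z,y)$, then $z'$ is an $(r+1)$-gate for $(p,y)$.
\end{lemma}

\begin{proof}
Let $a\in\Ball(p,r+1)$. It is equal or adjacent to some $a'\in\Ball(p,r)$, and $z\in I(a',y)$. Hence there is $b\in I(a,y)$ with $d(b,z)\leq\beta$. Then $z'\in I(b,y)\subseteq I(a,y)$.
\end{proof}

To prove termination, we need to rank the candidates for a gate by a quantity that does not refer to $y$. Define the $G$-invariant function
\[
D(p,z)=\sum_{a\in\Ball(p,\beta)}\big(d(a,z)-d(p,z)\big).
\]

\begin{lemma}\label{lem:defect}
If $z\in I(p,y)$, then $D(p,y)\leq D(p,z)$, with equality if and only if $z$ is a $\beta$-gate for $(p,y)$.
\end{lemma}

\begin{proof}
Since $d(p,y)=d(p,z)+d(z,y)$, we have
\[
D(p,z)-D(p,y)=\sum_{a\in\Ball(p,\beta)}\big(d(a,z)+d(z,y)-d(a,y)\big).
\]
Each term is non-negative, and vanishes exactly when $z\in I(a,y)$.
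\end{proof}

\section{The voracious normal form}\label{sec:nf}

\subsection{Arrows}

Choose representatives $v_1,\ldots,v_n$ of the vertex orbits. An \emph{arrow} is a triple $\alpha=(i,g,j)$ with $1\leq i,j\leq n$ and $g\in G$. Its \emph{origin} is the vertex $v_i$ and its \emph{endpoint} is the vertex $gv_j$. We set
\[
|\alpha|=d(v_i,gv_j),\qquad D(\alpha)=D(v_i,gv_j).
\]
Arrows form a groupoid under $(i,g,j)(j,h,k)=(i,gh,k)$, with identities $(i,\id,i)$. When $n=1$, this groupoid is just $G$.

We have $|\alpha\alpha'|\leq|\alpha|+|\alpha'|$ whenever the product is defined. An arrow $\xi$ is a \emph{prefix} of $\alpha$ if they have the same origin and $|\xi|+|\xi^{-1}\alpha|=|\alpha|$. Equivalently, they have the same origin and the endpoint of $\xi$ lies on a geodesic from this origin to the endpoint of $\alpha$.

Let $t_2,\ldots,t_n$ be a basis of $F_{n-1}$, let $t_1=\id$, and put
\[
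\phi(i,g,j)=t_i^{-1}gt_j\in G*F_{n-1}.
\]
The following is the usual description of the universal group of a groupoid \cite{Higgins}.

\begin{lemma}\label{lem:universal}
Every element of $G*F_{n-1}$ is uniquely of the form $\phi(\alpha_1)\cdots\phi(\alpha_m)$, where $m\geq0$, no $\alpha_i$ is an identity, and no product $\alpha_i\alpha_{i+1}$ is defined.
\end{lemma}

\begin{proof}
Take all non-identity arrows as an alphabet. Replace each composable pair by its product, or by the empty word if the product is an identity. These rules shorten words, and associativity resolves their overlaps, so they form a complete system. Its irreducible words are the sequences in the statement. The monoid it presents is a group. The map $\phi$ is an isomorphism from this group onto $G*F_{n-1}$, with inverse given by $g\mapsto(1,g,1)$ and $t_j\mapsto(1,\id,j)$.
\end{proof}

\subsection{Heads}

Let $A$ now be the set of non-identity arrows $\xi$ with $|\xi|\leq M$. We call them \emph{letters}. There are finitely many, because balls and vertex stabilisers are finite. Fix a total order $<$ on $A$ such that $\xi<\eta$ whenever
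\begin{equation}\label{eq:order}
D(\xi)<D(\eta),\qquad\text{or}\qquad D(\xi)=D(\eta)\ \text{ and }\ |\xi|>|\eta|.
\end{equation}

\begin{defin}
Let $\alpha$ be a non-identity arrow. If $|\alpha|\leq M$, set $\hd(\alpha)=\alpha$. If $|\alpha|>M$, let $\hd(\alpha)$ be the least letter that is a prefix of $\alpha$.
\end{defin}

The head plays the role of $\pi_B$, as the next lemma shows.

\begin{lemma}\label{lem:head}
Let $\alpha$ be a non-identity arrow with origin $p$ and endpoint $y$.
\begin{enumerate}
\item The endpoint of $\hd(\alpha)$ is a $\beta$-gate for $(p,y)$. In particular, $|\hd(\alpha)|>0$ if $|\alpha|>0$.
\item If a letter $\xi$ is a prefix of $\alpha$ and $|\xi|<|\alpha|$, then $\hd(\alpha)\leq\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|\alpha|\leq M$. The endpoint of the head is $y$, which is a $\beta$-gate. In (2) we have $D(\alpha)\leq D(\xi)$ by Lemma \ref{lem:defect}, so $\alpha<\xi$ by \eqref{eq:order}.

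Suppose that $|\alpha|>M$. Then (2) holds by definition. The gate given by Lemma \ref{lem:gate} differs from $p$, so it is the endpoint of a letter $\eta$ that is a prefix of $\alpha$. By Lemma \ref{lem:defect} and \eqref{eq:order},
\[
D(\alpha)\leq D(\hd(\alpha))\leq D(\eta)=D(\alp)
\]
where $\alp=\alpha$; the equality case of Lemma \ref{lem:defect} gives (1).
\end{proof}

\begin{defin}
The \emph{voracious normal form} $\nf(\alpha)\in A^*$ of an arrow $\alpha$ is the empty word if $\alpha$ is an identity. Otherwise it is the letter $\hd(\alpha)$ followed by $\nf(\hd(\alpha)^{-1}\alpha)$. A non-empty word $(\xi_1,\ldots,\xi_m)$ is \emph{composable} if the product $\xi_1\cdots\xi_m$ is defined, and \emph{normal} if it is the voracious normal form of this product.
\end{defin}

The recursion stops by Lemma \ref{lem:head}(1). The lengths of the letters of $\nf(\alpha)$ add up to $|\alpha|$, and they are all positive if $|\alpha|>0$. Every one-letter word is normal.

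\subsection{Local recognition}

Set $k=2M+1$.

\begin{prop}\label{prop:local}
A composable word is normal provided that all its non-empty subwords of at most $k$ consecutive letters are normal.
\end{prop}

\begin{proof}
Let the word be $(\xi_1,\ldots,\xi_m)$. We induct on $m$, and may assume that $m>k$ and that $(\xi_2,\ldots,\xi_m)$ is normal. Put $\alpha=\xi_1\cdots\xi_m$ and $\alpha'=\xi_1\cdots\xi_k$. We must show that $\hd(\alpha)=\xi_1$.

Let $p_0$ be the origin of $\alpha$, and let $p_i$ be the endpoint of $\xi_1\cdots\xi_i$. Write $y=p_m$ and $w=p_k$. For $1\leq i<m$ we have $\xi_{i+1}=\hd(\xi_{i+1}\cdots\xi_m)$. Translating Lemma \ref{lem:head}(1) by the $G$-component of $\xi_1\cdots\xi_i$, we see that $p_{i+1}$ is a $\beta$-gate for $(p_i,y)$. Since $p_1$ is a $0$-gate for $(p_1,y)$, repeated use of Lemma \ref{lem:iterate} shows that $w$ is a $2M$-gate for $(p_1,y)$. As $d(p_0,p_1)\leq M$, it follows that
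\begin{equation}\label{eq:same}
d(a,y)=d(a,w)+d(w,y)\qquad\text{for all }a\in\Ball(p_0,M).
\end{equation}
Subtracting the case $a=p_0$ shows that a vertex of $\Ball(p_0,M)$ lies in $I(p_0,y)$ if and only if it lies in $I(p_0,w)$. So the same letters are prefixes of $\alpha$ and of $\alpha'$.

The word $(\xi_1,\ldots,\xi_k)$ is normal and has more than one letter, so $|\alpha'|>M$. By \eqref{eq:same}, also $|\alpha|>M$. Both heads are therefore the least element of the same set of letters, and $\hd(\alpha)=\hd(\alpha')=\xi_1$.
\end{proof}

\section{Termination}\label{sec:termination}

\begin{defin}
The system $\R$ on $A$ has one rule
\[
(\xi_1,\ldots,\xi_m)\longrightarrow\nf(\xi_1\cdots\xi_m)
\]
for each composable word with $2\leq m\leq k$ that is not normal.
\end{defin}

\begin{prop}\label{prop:terminate}
The system $\R$ is terminating.
\end{prop}

\begin{proof}
For any word $x\in A^*$, composable or not, let $L(x)$ be the sum of the lengths of its letters, and let $Z(x)$ be its number of letters of length zero. Compare words first by $L$, then by $Z$, and then lexicographically from the left using $<$. Only finitely many words have given values of $L$ and $Z$, so there is no infinite descending sequence. We show that applying a rule $u\to v$ makes any word smaller. Write $u=(\xi_1,\ldots,\xi_m)$ and $\alpha=\xi_1\cdots\xi_m$.

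We have $L(v)=|\alpha|\leq L(u)$, and we may assume equality. Suppose first that $Z(u)>0$. If $|\alpha|>0$, then $Z(v)=0$. If $|\alpha|=0$, then $Z(v)\leq1<m=Z(u)$. In both cases $Z$ decreases.

Now suppose that $Z(u)=0$, so that also $Z(v)=0$. The words $u$ and $v$ are distinct and have the same value of $L$, so neither is an initial subword of the other. Let $i$ be the first position where they differ, and put $\gamma=\xi_i\cdots\xi_m$. The $i$-th letter of $v$ is $\hd(\gamma)$. We have $i<m$, because $\hd(\xi_m)=\xi_m$. The equality $L(u)=|\alpha|$ implies that $\xi_i$ is a prefix of $\gamma$ with $|\xi_i|<|\gamma|$. By Lemma \ref{lem:head}(2), $\hd(\gamma)<\xi_i$. Thus replacing $u$ by $v$ inside any word preserves $L$ and $Z$, and lowers the word lexicographically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
The system $\R$ is finite and terminating. The map $\phi$ extends to a homomorphism $A^*\to G*F_{n-1}$ which respects the rules. It is surjective by Lemma \ref{lem:universal}, since every non-identity arrow is a product of letters.

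Split an irreducible word $x$ into its maximal composable subwords. By Proposition \ref{prop:local}, these are $\nf(\alpha_1),\ldots,\nf(\alpha_m)$ for some non-identity arrows $\alpha_i$. By maximality, no product $\alpha_i\alpha_{i+1}$ is defined. Lemma \ref{lem:universal} shows that $\phi(x)$ determines the $\alpha_i$, and hence determines $x$. Lemma \ref{lem:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (2) and the first assertion of (3) follow from Theorem \ref{thm:graph} and Propositions \ref{prop:building} and \ref{prop:wm}. A group with a finite complete rewriting system is of type $F_\infty$ \cite{Brown}, and this property passes from $G*F_r$ to its retract $G$.

For (1), let $G$ be an Artin group of FC type. Let $X$ be the graph with vertex set $G$ in which two elements are adjacent if they lie in a common cell of the universal cover of the Salvetti complex. It is connected and locally finite, and $G$ acts simply transitively on its vertices. Huang and Osajda \cite{HO-Helly} proved that $X$ is a Helly graph: every family of pairwise intersecting balls has a common vertex. If $a,a'$ are the two vertices in condition (T) or (Q), then the balls
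\[
\Ball(a,1),\qquad\Ball(a',1),\qquad\Ball(y,d(a,y)-1)
\]
intersect pairwise, and a common vertex is a common successor of $a$ and $a'$. So $X$ is weakly modular, and (2) applies.
\end{proof}

\end{document}
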